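\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{tho}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[lem]{Example}
\newtheorem{asp}{Assumption}
\newcommand{\ud}{\mathrm d}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\dd}{\mathfrak D}
\newcommand{\sT}{\mathsf T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Fast advection asymptotics for self-advected stochastic viscous fluids
and a kinetic SPDE on graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A passive density in a fast incompressible flow converges to the solution of a
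stochastic partial differential equation (SPDE) on a graph, obtained by
averaging every term along the streamlines. We study this limit when the
density is the vorticity, and so generates the flow that carries it. We consider
the two-dimensional Navier--Stokes equation near Couette flow, with viscosity
$\epsilon$, a white-in-time force of the critical size $\sqrt\epsilon$, and a
hyperviscosity whose ratio to the viscosity may vanish like a small power of
$\epsilon$. On the time scale $1/\epsilon$ we prove convergence, at a polynomial
rate, to a closed nonlinear SPDE on the graph. The limit is not the streamline
average. It contains an eddy viscosity and an eddy force, both computed from the
linearized Euler equation. This justifies the kinetic theory of jets for this
model. The proof has three ingredients: a weighted energy estimate that closes
at the critical size of the force, sharp regularity estimates for the eddy
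terms, and a quantitative law of large numbers for the Reynolds stress.
\end{abstract}

\noindent\textbf{Keywords:} stochastic Navier--Stokes equation, SPDE on graph,
fast advection asymptotics, Reynolds stress, inviscid damping

\noindent\textbf{MSC Classification:} 60H15, 35Q30, 35R02, 76F55

\section{Introduction}

Let $H$ be the stream function of a steady planar incompressible flow. Suppose
that a density is carried by this flow and is exposed to a viscosity of size
$\epsilon$ and a random source of size $\sqrt\epsilon$. These perturbations
matter after a time of order $1/\epsilon$. With that time as the unit, and with
a slow reaction included, the density obeys
\begin{equation}\label{passive}
\partial_t\theta_\epsilon=\tfrac12\Delta\theta_\epsilon
+\tfrac1\epsilon\nabla^\perp H\cdot\nabla\theta_\epsilon
+\mathsf b(\theta_\epsilon)+\mathsf g(\theta_\epsilon)\partial_t\mathcal W .
\end{equation}
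Building on \cite{FW}, Cerrai and Freidlin \cite{CF} showed that
$\theta_\epsilon$ converges as $\epsilon\to0$ to the solution of an SPDE on the
graph of $H$, under a nondegeneracy condition on the period of the motion. That
SPDE is the term-by-term streamline average of \eqref{passive}, and we call it
the \emph{projected equation}. Rougher noise is treated in \cite{CX}. For radial
Hamiltonians with one critical point, Cui and Sheng \cite{CS} proved that the
exponential Euler scheme is asymptotic preserving (AP): it reproduces the
projected equation in the limit. Several critical points are covered in
\cite{CLS}, and a spatial discretization of the limit in \cite{CKS}.

In all these works the flow is prescribed. They do not describe the stochastic
fluid itself, whose vorticity $\omega$ determines the velocity $\mathbf u$. In
the same scaling the fluid obeys
\begin{equation}\label{NS}
\ud\omega+\tfrac1\epsilon\,\mathbf u\cdot\nabla\omega\,\ud t
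=(\Delta-\mu\Delta^2)\omega\,\ud t+\ud\mathcal W,\qquad
\operatorname{curl}\mathbf u=\omega,\quad\operatorname{div}\mathbf u=0 .
\end{equation}
We have included a hyperviscosity of relative strength $\mu$, as is usual in
models and simulations of two-dimensional turbulence. The ratio of force to
viscosity in \eqref{NS} is that of Kuksin's Eulerian limit \cite{K,KS}. Finding
the slow motion in this limit is a long-standing problem; see \cite{SW} for a
finite-dimensional model. The question of this paper is
\emph{whether the fluid converges to an SPDE on a graph, and if so to which
one}.

We answer it on the cylinder $\T\times\R$, for flows that are close to the
Couette flow $(y,0)$ in a sense independent of $\epsilon$. The graph is then the
$y$-axis. Write $\mathbf u=(y+V(t,y),0)+u$, where the eddy velocity $u$ has zero
mean in $x$ and vorticity $w$. Let $W_0$ be the part of the noise that acts on
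$V$. Theorem \ref{main} gives an absolute constant $\gamma>0$ such that, for
$\epsilon^\gamma\le\mu\le1$ and with probability at least $1-C\epsilon^\gamma$,
\[
\sup_{t\le\sT\wedge\tau_*}\|V(t)-\bar V^\mu(t)\|_{H^3}\le C\epsilon^\gamma,
\qquad \sup_{t\le\sT\wedge\tau_*}\|w(t)\|_{L^2}\le\epsilon^{3/8}.
\]
Here $\tau_*$ is the exit time of $W_0$ from a fixed ball, and $\bar V^\mu$
solves a closed SPDE on the graph. If $\mu\to0$ together with $\epsilon$, the
hyperviscosity leaves no trace, and the limit solves
\begin{equation}\label{kinetic}
\ud\bar V=\big(1+\kappa[\bar V]\big)\partial_y^2\bar V\,\ud t
+\Theta[\bar V]\,\ud t+\ud W_0 .
\end{equation}
The eddy viscosity $\kappa\ge0$ and the eddy force $\Theta$ are nonlocal,
nonlinear functionals of the profile, given in \eqref{formula}. The projected
equation is \eqref{kinetic} with these two terms removed. We prove that their
total contribution never vanishes when the noise depends on $x$. So the
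averaging rule that is valid for \eqref{passive} fails for the fluid. The eddies
do disappear in the limit, but their velocity has size $\sqrt\epsilon$ and acts
on $V$ through a quadratic term multiplied by $1/\epsilon$.

Equations of the type \eqref{kinetic} were derived formally by Bouchet, Nardini
and Tangarife \cite{BNT} in their kinetic theory of jets. They are closely
related to the quasilinear closure of Farrell and Ioannou \cite{FI}. The closest
rigorous result known to us is the averaging principle of Arbon and Bedrossian
\cite{AB} near Couette flow in a channel. They need no hyperviscosity. However,
the $x$-dependent part of their force is smaller than $\sqrt\epsilon$ by a power
of $\epsilon$, so the effect of the eddies on the mean flow vanishes in the
limit. To our knowledge, Theorem \ref{main} is the first derivation of the
kinetic equation from a nonlinear fluid equation in the regime where that effect
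is of order one. It does not cover $\mu=0$, so neither result contains the
other.

There are three difficulties. First, the fast dynamics has no spectral gap
uniformly in $\epsilon$, and $w$ is much larger than $\sqrt\epsilon$. We control
the eddy velocity in a time-integrated sense with a ghost weight. This device
goes back to Alinhac \cite{Al}, and was used for shear flows in
\cite{Z,BVW,DWZ}. Second, the eddy terms have the same order as the Laplacian,
so they must be estimated with a loss of exactly two derivatives. We do this by
a pointwise majorant in Fourier space, after straightening the shear as in
\cite{BM}. Third, the Reynolds stress has to be averaged with a rate. We freeze
the profile on short windows, following Khasminskii \cite{Kh}, and use that the
eddies move in one direction in frequency.

Section \ref{S2} fixes the setting. Section \ref{S3} studies the linearized
semigroup and the eddy terms. The limiting SPDE is solved in section \ref{S4},
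and the convergence theorem is proved in section \ref{S5}.

\section{Preliminaries}\label{S2}

We write $X\lesssim Y$ if $X\le CY$ for an absolute constant $C$, and $c$ denotes
positive absolute constants. Constants $C_\sT$ may also depend on the final time
$\sT$ and on the law of $W_0$. No constant depends on $\epsilon$ or $\mu$.

\subsection{Hamiltonian, graph, and projection}

Let $\T=\R/2\pi\mathbb Z$, with $\ud x$ of total mass one, and let
$\nabla^\perp=(-\partial_y,\partial_x)$. The Couette flow has the Hamiltonian
$H=-y^2/2$. The components of its level sets are the circles $\T\times\{y\}$.
Hence the graph is the real line, and the projection onto it is
$f^\wedge(y)=\int_\T f(x,y)\,\ud x$.

For a function $w$ with $w^\wedge=0$, set
$u[w]=(u_1,u_2)=\nabla^\perp\Delta^{-1}w$ and
\[
Q(w,\tilde w)=(u_2[w]\,\tilde w)^\wedge,\qquad
Q(w)=Q(w,w)=-\partial_y(u_1u_2)^\wedge .
\]
We write $w_k(y)$ for the Fourier modes in $x$, and $\hat w(k,\eta)$ for the
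unitary Fourier transform. Here $k\in\mathbb Z\setminus\{0\}$, and we put
$\xi=(k,\eta)$ and $\la\zeta\ra=(1+\zeta^2)^{1/2}$. The symbols $\|\cdot\|$ and
$\la\cdot,\cdot\ra$ refer to $L^2$. Throughout,
\[
\rho=\tfrac35,\qquad r=\tfrac{21}{20},\qquad
\|w\|_j=\|\partial_x^jw\|,\qquad
[w]_j=\big\||k|^j\la\eta/k\ra^{-\rho}\hat w\big\|\quad(j=0,1).
\]
On the graph we use the Besov spaces $B^q=B^q_{2,\infty}(\R)$, with
\[
\|g\|_{B^q}=\sup_{i\ge0}\,2^{iq}\|\hat g\|_{L^2(2^i\le\la\eta\ra<2^{i+1})}.
\]
We need three standard facts. One has $H^q\subset B^q\subset H^{q'}$ for $q'<q$.
The space $B^r$ is an algebra, and $\|\hat g\|_{L^1}\lesssim\|g\|_{B^r}$.
Finally, $B^r$ is a real interpolation space between $L^2$ and $H^2$ \cite{BL}.
The admissible mean profiles are $U=y+V$ with $V$ in the set
\[
\B=\{V\in L^2(\R):\ \|V'\|_{B^{r+1}}\le\delta_0\}.
\]
The small absolute constant $\delta_0$ is fixed in section \ref{S3}. In
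particular, $\|V'\|_{H^2}\lesssim\delta_0$ and $\frac34\le U'\le\frac54$ on $\B$.

\subsection{Main assumptions}

Let $\delta>0$ be the absolute constant chosen in Proposition \ref{wp}.

\begin{asp}\label{A1}
The noise is $\mathcal W=-\partial_yW_0+\sum_le_l\beta_l$. Here $W_0$ is an
$H^4(\R)$-valued Wiener process, and the $\beta_l$ are independent Brownian
motions, all with respect to one filtration $(\mathcal G_t)$. Moreover,
$e_l^\wedge=0$ and $\sigma^2:=\sum_l\|e_l\|_{H^3}^2\le\delta^2$.
\end{asp}

\begin{asp}\label{A2}
The initial data are deterministic. They satisfy
$\|V^{\rm in}\|_{H^4}\le\delta$, $w^{\rm in}\in H^3$ and
$\|w^{\rm in}\|_1\le\epsilon^{2/5}$.
\end{asp}

Both assumptions are in force from now on. The objects $W_0$, $e_l$ and
$V^{\rm in}$ do not depend on $\epsilon$. Define
\[
\tau_*=\inf\{t\ge0:\|W_0(t)\|_{H^4}\ge\delta\}.
\]
Then $\tau_*>0$ almost surely, and $\tau_*=\infty$ if $W_0=0$. We replace $W_0$
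by $W_0(\cdot\wedge\tau_*)$. This changes nothing before $\tau_*$, and it lets
us work on a deterministic interval $[0,\sT]$.

\subsection{Stochastic vorticity equation}

Put $\D=-\Delta+\mu\Delta^2$. With $\omega=-U'+w$ and $\mathbf u=(U,0)+u[w]$,
equation \eqref{NS} becomes
\begin{align}
\ud V&=\big(-\D V+\epsilon^{-1}Q(w)\big)\ud t+\ud W_0,\label{V}\\
\ud w&=\big(\epsilon^{-1}L_Vw-\D w-\epsilon^{-1}N(w)\big)\ud t
+\textstyle\sum_le_l\,\ud\beta_l,\label{w}
\end{align}
where
\[
L_Vw=-U\partial_xw+V''u_2[w],\qquad N(w)=u\cdot\nabla w-(u\cdot\nabla w)^\wedge .
\]
For fixed $\epsilon,\mu>0$ there is a unique global adapted solution, with
$(V,w)$ continuous in $H^4\times H^3$. This is the usual theory of
two-dimensional flows with additive noise (cf.\ \cite{KS}), applied in the
sheared coordinate $x-ty/\epsilon$. The Couette flow has constant vorticity and
does not enter the enstrophy balance. In the same coordinate, the term
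$y\partial_x$ becomes the time derivative of any Fourier weight that we use.
Hence the energy identities below do not require $y\partial_xw\in L^2$.

\section{Linearized dynamics and eddy terms}\label{S3}

\subsection{Regularity of semigroup}

\begin{lem}\label{prod}
One has
$|\la\varphi\,u_2[w],\tilde w\ra|\lesssim\|\varphi\|_{H^\rho(\R)}[w]_0[\tilde w]_0$.
Equivalently, $\|Q(w,\tilde w)\|_{H^{-\rho}}\lesssim[w]_0[\tilde w]_0$.
\end{lem}

\begin{proof}
We have $|\hat u_2|=|k|^{-1}\la\eta/k\ra^{-2}|\hat w|$. Therefore, for each $k$,
\[
\|\hat u_2(k,\cdot)\|_{L^1}+\|\la\eta/k\ra^\rho\hat u_2(k,\cdot)\|_{L^2}
\lesssim\|\la\eta/k\ra^{-\rho}\hat w(k,\cdot)\|_{L^2}.
\]
Also $\la\eta/k\ra^\rho\lesssim\la\eta-\eta'\ra^\rho+\la\eta'/k\ra^\rho$ and
$\|\hat\varphi\|_{L^1}\lesssim\|\varphi\|_{H^\rho}$. Young's inequality gives
$\|\la\eta/k\ra^\rho\widehat{\varphi u_2}\|\lesssim\|\varphi\|_{H^\rho}[w]_0$.
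\end{proof}

Let $M$ be the Fourier multiplier with symbol $\mathsf m(\eta/k)$, where
\[
\mathsf m(\zeta)=\int_{-\infty}^\zeta\la\zeta'\ra^{-2\rho}\ud\zeta'.
\]
It is bounded and nonnegative, and $\mathsf m(\zeta)\lesssim|\zeta|^{-1/5}$ for
$\zeta\le-1$.

\begin{lem}\label{ghost}
If $\delta_0$ is small, then for $V\in\B$ and $\lambda\in\{0,1\}$,
\[
2\la(\lambda+M)w,L_Vw\ra\le-\tfrac12[w]_0^2 .
\]
\end{lem}

\begin{proof}
In Fourier variables $-y\partial_x$ is $k\partial_\eta$, so this term contributes
exactly $-[w]_0^2$. The skew-adjoint term $-V\partial_x$ contributes
$\la[V\partial_x,M]w,w\ra$. With $\zeta=\eta-\eta'$, the mean value theorem and
Peetre's inequality give
\[
|k|\,|\mathsf m(\eta/k)-\mathsf m(\eta'/k)|
\lesssim|\zeta|\la\zeta\ra^{2\rho}\la\eta/k\ra^{-\rho}\la\eta'/k\ra^{-\rho}.
\]
Since
$\int|\zeta|\la\zeta\ra^{2\rho}|\hat V(\zeta)|\ud\zeta\lesssim\|V'\|_{H^2}$, this
contribution is $O(\delta_0)[w]_0^2$. The same bound holds for the term
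$V''u_2$, by Lemma \ref{prod}.
\end{proof}

The operators $\partial_x$ and $L_V$ commute, and so do $M$ and $\D$. Hence, for
$\epsilon\ge0$, $\mu\in[0,1]$ and $w(s)=e^{s(L_V-\epsilon\D)}e$, Lemma
\ref{ghost} yields
\begin{equation}\label{lin}
\sup_{s\ge0}\|w(s)\|_j^2+\int_0^\infty[w]_j^2\,\ud s\lesssim\|e\|_j^2,\qquad
\int_S^\infty[w]_0^2\,\ud s\le2\la Mw(S),w(S)\ra .
\end{equation}

\subsection{Eddy viscosity and eddy force}

For $V\in\B$ and $w_l(s)=e^{sL_V}e_l$, define
\[
\F[V]=\sum_l\int_0^\infty Q(w_l(s))\,\ud s,\qquad
\mathcal R[V]=\sum_l\int_0^\infty\big(u_1[w_l]\,u_2[w_l]\big)^\wedge\ud s .
\]
We have $\|u[w]\|\le[w]_0$. So by Lemma \ref{prod} and \eqref{lin}, these
expressions converge absolutely in $H^{-\rho}$ and in $L^1$, respectively, and
\begin{equation}\label{stress}
\F[V]=-\partial_y\mathcal R[V],\qquad\|\mathcal R[V]\|_{L^1}\lesssim\sigma^2 .
\end{equation}
To obtain more regularity we use the displacement of fluid particles across the
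streamlines. For $w(s)=e^{sL_V}e$, it is
\[
\Xi^S(x,y)=\int_0^Su_2[w(s)]\big(x+sU(y),y\big)\,\ud s .
\]

\begin{lem}\label{disp}
Let $\delta_0$ be small, $V,\tilde V\in\B$ and $e\in H^2$. Then $\Xi^S$
converges in $L^2$ to a limit $\Xi$ as $S\to\infty$. If $\tilde\Xi$ corresponds
to $\tilde V$, then
\begin{gather}
\|\Xi_k\|_{B^r}\lesssim\|e_k\|_{H^2},\qquad
\|\Xi_k-\tilde\Xi_k\|\lesssim\|e_k\|_{H^2}\|V-\tilde V\|_{H^2},\label{Xi}\\
\sup_{s\ge0}\|(\partial_y+sU'\partial_x)w(s)\|\lesssim\|e\|_{H^2}.\label{J}
\end{gather}
\end{lem}

\begin{proof}
We use the variable $z=U(y)$. Composition with $U^{\pm1}$ is bounded on $L^2$
and on $H^2$, hence on $B^r$. So the coefficients
\[
a=(U'^2-1)\circ U^{-1},\qquad b=U''\circ U^{-1}
\]
satisfy $\|a\|_{B^r}+\|b\|_{B^r}\lesssim\delta_0$.

Fix $k$, and write $w_k=e^{-iksz}f(s,z)$ and
$(\Delta^{-1}w)_k=e^{-iksz}\phi(s,z)$. Set $D_s=\partial_z-iks$ and
$g=e_k\circ U^{-1}$. The equation $\partial_sw=L_Vw$ is equivalent to
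\[
f=g+ikb\int_0^s\phi\,\ud s',\qquad f=\big((1+a)D_s^2+bD_s-k^2\big)\phi .
\]
In terms of $p=(D_s^2-k^2)\phi$, it reads
\begin{equation}\label{p}
p=g+ikb\int_0^s\phi\,\ud s'-aD_s^2\phi-bD_s\phi,\qquad
\hat\phi(s,\eta)=-\frac{\hat p(s,\eta)}{k^2+(\eta-ks)^2}.
\end{equation}
Let $P(\eta)=\sup_{s\ge0}|\hat p(s,\eta)|$. Then
\begin{equation}\label{maj}
\int_0^\infty|k\hat\phi(s,\eta)|\,\ud s\le\pi P(\eta),\qquad
|\widehat{D_s^2\phi}|+|\widehat{D_s\phi}|\le2P .
\end{equation}
So the Fourier transform of the last three terms in \eqref{p} is bounded,
uniformly in $s$, by $C(|\hat a|+|\hat b|)*P$.

Give $p$ the $B^r$ norm of the function whose Fourier transform is $P$. The space
$B^r$ is an algebra, and its norm depends only on the modulus of the Fourier
transform. Hence, for small $\delta_0$, equation \eqref{p} is solved by a Neumann
series, and the norm of $p$ is at most $2\|g\|_{B^r}\lesssim\|e_k\|_{H^2}$. By
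uniqueness for $\partial_sw=L_Vw$, this solution is the one we started from.

Now $\Xi^S_k\circ U^{-1}=ik\int_0^S\phi\,\ud s$. So \eqref{maj} gives the
convergence of $\Xi^S$ and the first bound in \eqref{Xi}. It also gives
$\sup_s\|f(s)\|_{H^1}\lesssim\|e_k\|_{H^2}$, which implies \eqref{J}.

For the second bound in \eqref{Xi}, differentiation along the segment from $U$
to $\tilde U$ shows that
\begin{equation}\label{comp}
\|\varphi\circ U^{\pm1}-\varphi\circ\tilde U^{\pm1}\|
\lesssim\|\varphi'\|\,\|V-\tilde V\|_{L^\infty}.
\end{equation}
Thus $\|a-\tilde a\|+\|b-\tilde b\|\lesssim\|V-\tilde V\|_{H^2}$ and
$\|g-\tilde g\|\lesssim\|e_k\|_{H^1}\|V-\tilde V\|_{H^2}$. Subtracting the two
equations \eqref{p}, we find that $P_*=\sup_s|\hat p-\hat{\tilde p}|$ satisfies
\[
P_*\le|\widehat{g-\tilde g}|
+C\big(|\widehat{a-\tilde a}|+|\widehat{b-\tilde b}|\big)*P
+C\big(|\hat{\tilde a}|+|\hat{\tilde b}|\big)*P_* .
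\]
Take the $L^2$ norm. We have $\|P\|_{L^1}\lesssim\|e_k\|_{H^2}$, and the last
term can be absorbed. This gives
$\|P_*\|\lesssim\|e_k\|_{H^2}\|V-\tilde V\|_{H^2}$. We conclude by \eqref{maj},
returning to the variable $y$ with \eqref{comp}.
\end{proof}

\begin{prop}\label{force}
Let $V,\tilde V\in\B$, and let $\Xi_l$ be the displacement generated by $e_l$.
Then
\begin{equation}\label{formula}
\F[V]=\kappa[V]V''+\Theta[V],\qquad
\kappa[V]=\tfrac12\sum_l(\Xi_l^2)^\wedge,\qquad
\Theta[V]=\sum_l(e_l\Xi_l)^\wedge .
\end{equation}
Moreover,
\begin{gather}
\|\F[V]\|_{B^r}\lesssim\sigma^2,\qquad
\|\F[V]-\F[\tilde V]\|\lesssim\sigma^2\|V-\tilde V\|_{H^2},\label{Fb}\\
\int_\R U'\,\mathcal R[V]\,\ud y=\tfrac12\sum_l\|u[e_l]\|^2 .\label{energy}
\end{gather}
In particular, $\F[V]\ne0$ whenever $\sigma>0$.
\end{prop}

\begin{proof}
Integrating along the shear gives $w(s,x+sU,y)=e+V''\Xi^s$. A shift in $x$ does
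not change the projection, so
\[
\int_0^SQ(w(s))\,\ud s=\int_0^S\big(\partial_s\Xi^s\,(e+V''\Xi^s)\big)^\wedge\ud s
=\big(e\,\Xi^S+\tfrac12V''(\Xi^S)^2\big)^\wedge .
\]
Letting $S\to\infty$ proves \eqref{formula}. To get \eqref{Fb}, expand
\eqref{formula} in the modes $k$ and use \eqref{Xi}, the algebra property, and
$B^r\subset L^\infty$.

The energy identity for the linearized Euler equation is
\[
\frac{\ud}{\ud s}\tfrac12\|u\|^2=-\int_\R U'(u_1u_2)^\wedge\ud y .
\]
By \eqref{lin}, both $\|u\|^2$ and the right-hand side are integrable in $s$.
Hence $\|u(s)\|\to0$, and \eqref{energy} follows. If $\sigma>0$, then
$\mathcal R[V]$ is a nonzero integrable function, so its derivative is not zero.
\end{proof}

The expression of the vorticity flux through the displacement goes back to
Taylor \cite{Ta}. Identity \eqref{energy} says that all the energy injected into
the eddies is passed on to the mean flow. A local form of this balance is used
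in the physics literature \cite{La}.

\begin{exam}
For the Couette flow itself, $\hat w(s,k,\eta)=\hat e(k,\eta+ks)$. Therefore
$\kappa[0]$ and $\Theta[0]$ are given by \eqref{formula} with
\[
\hat\Xi_l(k,\eta)=-\frac ik\Big(\frac\pi2+\arctan\frac\eta k\Big)\hat e_l(k,\eta).
\]
\end{exam}

\subsection{Vanishing dissipation}

\begin{prop}\label{visc}
Let $V\in\B$, $\epsilon\in(0,1]$, $\mu\in[0,1]$ and
$w_l^\epsilon(s)=e^{s(L_V-\epsilon\D)}e_l$. For every $S'\ge\epsilon^{-1/20}$,
\[
\Big\|\sum_l\int_0^{S'}Q(w_l^\epsilon(s))\,\ud s-\F[V]\Big\|_{H^{-\rho}}
\lesssim\epsilon^{1/100}\sigma^2 .
\]
\end{prop}

\begin{proof}
It suffices to treat one function $e$ with $\|e\|_{H^2}=1$. Let $w^\epsilon$ and
$w$ be the viscous and the inviscid solution, and let $S=\epsilon^{-1/20}$.

\emph{Step 1: the inviscid eddies leave in frequency.}
Take a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,-\frac12]$ and
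$\chi=1$ on $[-\frac14,\infty)$. Let $X$ be the multiplier $\chi(\eta/(kS))$.
The commutator $[X,U']$ has norm at most
$CS^{-1}\int|\zeta||\widehat{V'}|\,\ud\zeta\lesssim S^{-1}$. We divide \eqref{J}
by $ik$ and apply $X$. This gives
\[
\|(\eta/k+SU')Xw(S)\|\lesssim1 .
\]
On the support of $X$ we have $\eta/k\ge-S/2$, while $U'\ge\frac34$. Pairing with
$Xw(S)$ therefore gives $\|Xw(S)\|\lesssim S^{-1}$. Where $\chi\ne1$, the symbol
of $M$ is $O(S^{-1/5})$. Hence
\begin{equation}\label{out}
\la Mw(S),w(S)\ra\lesssim S^{-1/5}.
\end{equation}

\emph{Step 2: comparison up to time $S$.}
By \eqref{J} and \eqref{lin}, $\|w(s)\|_{H^1}\lesssim S$ for $s\le S$. Let
$Y=e^{\Delta/R^2}$ with $R=\epsilon^{-1/4}$. The profile $U$ is Lipschitz, and
$\|V''u_2\|_{H^1}\lesssim\|w\|$. Therefore
\[
\|w-Yw\|+\|[Y,L_V]w\|\lesssim S/R,\qquad\|\D^{1/2}Yw\|\lesssim RS .
\]
The difference $v=w^\epsilon-Yw$ solves
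$\partial_sv=(L_V-\epsilon\D)v-\epsilon\D Yw-[Y,L_V]w$. By Lemma \ref{ghost} and
Young's inequality,
\[
\frac{\ud}{\ud s}\la(1+M)v,v\ra\lesssim\epsilon R^2S^2+\|v\|\,S/R .
\]
It follows that
\begin{equation}\label{fin}
\sup_{s\le S}\|w^\epsilon(s)-w(s)\|\lesssim\epsilon^{1/4}S^2=\epsilon^{3/20}.
\end{equation}

\emph{Step 3: conclusion.}
By \eqref{fin}, $\int_0^S[w^\epsilon-w]_0^2\,\ud s\lesssim\epsilon^{1/4}$. By
\eqref{lin}, \eqref{out} and \eqref{fin},
\[
\int_S^\infty\big([w^\epsilon]_0^2+[w]_0^2\big)\ud s
\lesssim S^{-1/5}+\epsilon^{3/10}\lesssim\epsilon^{1/100}.
\]
Lemma \ref{prod} and the first bound in \eqref{lin} finish the proof.
\end{proof}

\section{SPDE on graph}\label{S4}

For $\mu\in[0,1]$, the limiting equation is
\begin{equation}\label{limit}
\ud\bar V^\mu=\big(-\D\bar V^\mu+\F[\bar V^\mu]\big)\ud t+\ud W_0,\qquad
\bar V^\mu(0)=V^{\rm in}.
\end{equation}
For $\mu=0$ this is \eqref{kinetic}, by \eqref{formula}. Let
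$\I_\mu f(t)=\int_0^te^{-(t-t')\D}f(t')\,\ud t'$. The projected equation is
\eqref{limit} without $\F$. Its solution is
\[
Z^\mu(t)=e^{-t\D}V^{\rm in}+W_0(t)-\D\I_\mu W_0(t),
\]
and the mild form of \eqref{limit} is $\bar V^\mu=Z^\mu+\I_\mu\F[\bar V^\mu]$.

\begin{prop}\label{wp}
There is an absolute constant $\delta>0$ for which the following holds for every
$\mu\in[0,1]$.
\begin{enumerate}
\item[(i)] For every measurable $V:[0,\sT]\to\B$,
\begin{equation}\label{half}
\sup_{t\le\sT}\big\|\partial_y\big(Z^\mu+\I_\mu\F[V]\big)(t)\big\|_{B^{r+1}}
\le\delta_0/2 .
\end{equation}
\item[(ii)] Equation \eqref{limit} has a unique solution with values in $\B$. It
is adapted and continuous in $H^3$.
\item[(iii)] Suppose that $V:[0,\sT]\to\B$ satisfies $V=Z^\mu+\I_\mu\F[V]+E$,
and put $\varepsilon_E=\sup_t\|E(t)\|_{H^2}$. Then
$\sup_t\|V-\bar V^\mu\|_{H^3}\le C_\sT(\varepsilon_E+\varepsilon_E^c)$.
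\end{enumerate}
\end{prop}

\begin{proof}
On the shell $2^i\le\la\eta\ra<2^{i+1}$ with $i\ge1$, the symbol of $\D$ is at
least $c4^i$, and it varies by a bounded factor. On that shell, therefore,
$\I_\mu$ gains two derivatives and $\D\I_\mu$ is bounded, in the supremum norm in
time.

On the lowest shell, \eqref{stress} gives
$|\widehat{\F[V]}(\eta)|\lesssim\sigma^2|\eta|$. Hence the Fourier transform of
$\partial_y\I_\mu\F[V]$ is $O(\sigma^2)$ there. On the same shell,
$\partial_y\D e^{-t\D}$ has norm $O(\la t\ra^{-3/2})$, which is integrable.
Together with \eqref{Fb}, these facts bound the left-hand side of \eqref{half}
by $C(\delta+\sigma^2)$. This proves (i) for small $\delta$.

The energy estimate for $\partial_t+\D+1$ gives
\begin{equation}\label{maxreg}
\|e^{-t}\I_\mu f\|_{L^2_tH^2}+\|e^{-t}\I_\mu f\|_{L^\infty_tH^1}
\lesssim\|e^{-t}f\|_{L^2_tL^2}.
\end{equation}
The $\B$-valued paths form a closed subset of $L^2(0,\sT;H^2)$. By (i),
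\eqref{Fb} and \eqref{maxreg}, the map $V\mapsto Z^\mu+\I_\mu\F[V]$ sends this
set into itself, and for small $\delta$ it is a $\frac12$-contraction for the
norm $\|e^{-t}\cdot\|_{L^2_tH^2}$. Its fixed point is adapted, being a limit of
Picard iterates. It is continuous in $H^1$, and hence in $H^3$ by interpolation
with \eqref{half}. This proves (ii).

In the situation of (iii), the contraction property gives
$\|V-\bar V^\mu\|_{L^2_tH^2}\le C_\sT\varepsilon_E$. Then \eqref{maxreg} gives
$\sup_t\|V-\bar V^\mu\|_{H^1}\le C_\sT\varepsilon_E$. Both paths lie in $\B$ and
$r+2>3$, so interpolation completes the proof.
\end{proof}

\begin{prop}\label{mu0}
One has $\sup_{t\le\sT}\|\bar V^\mu-\bar V^0\|_{H^3}\le C_\sT\mu^c$. If
$\sigma>0$, then for every $\mu\in[0,1]$, almost surely,
$\bar V^\mu(t)\ne Z^\mu(t)$ for all small $t>0$.
\end{prop}

\begin{proof}
The path $\bar V^0$ satisfies the hypothesis of Proposition \ref{wp}(iii) with
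$E=\mu\I_\mu\partial_y^4\bar V^0$. We have $\|E\|_{H^{-1}}\le C_\sT\mu$, and
$\|E'\|_{H^2}\lesssim1$ by \eqref{half}. Hence $\|E\|_{H^2}\le C_\sT\mu^{1/4}$,
which gives the first claim.

By \eqref{Fb}, the path $\F[\bar V^\mu]$ is continuous in $L^2$. So
$(\bar V^\mu(t)-Z^\mu(t))/t\to\F[V^{\rm in}]$ as $t\to0$. This limit is not zero,
by Proposition \ref{force}.
\end{proof}

\section{Fast advection asymptotics}\label{S5}

In this section $\epsilon^\gamma\le\mu\le1$, and
\[
\Lambda=\epsilon^{-5/26},\qquad\text{so that}\quad\epsilon^{-1}=\Lambda^{5.2}.
\]
This is the frequency at which, in our estimates, dissipation takes over from
shearing. We write $X\preceq Y$ if $X\le C_\sT\,\mu^{-C}Y$ with an absolute
exponent $C$. Only finitely many such inequalities are used. We may therefore
take $\gamma$ so small that each of these factors is dominated by the fixed
negative power of $\Lambda$ that it multiplies. We may also assume
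$\epsilon\le\epsilon_0$, where $\epsilon_0$ depends on $\sT$ and the law of
$W_0$.

\subsection{Regularity of the eddies}

The total dissipation is measured by
\[
\dd_j(w)^2=\epsilon^{-1}[w]_j^2+\|\D^{1/2}w\|_j^2 .
\]

\begin{lem}\label{dis}
For $j=0,1$,
\begin{equation}\label{gap}
[w]_j\le\Lambda^{-2.6}\dd_j(w),\qquad
\Lambda^2\|w\|_j+\Lambda\|\nabla w\|_j+\|\Delta w\|_j\lesssim\mu^{-1/2}\dd_j(w).
\end{equation}
Moreover,
\begin{gather}
\epsilon^{-1}\|N(w)\|_1\preceq\Lambda^{1.9}\dd_1(w)^2,\label{N}\\
\epsilon^{-1}\|Q(w)\|_{H^{-\rho}}\lesssim\dd_0(w)^2,\qquad
\epsilon^{-1}\|Q(w)\|_{H^{14/13}}\preceq\Lambda^4\|w\|_1\dd_1(w).\label{Q}
\end{gather}
\end{lem}

\begin{proof}
Since $\la\eta/k\ra\le|\xi|$ and $\epsilon^{-1}=\Lambda^{4+2\rho}$, we have
$\epsilon^{-1}\la\eta/k\ra^{-2\rho}+|\xi|^4\ge\max(\Lambda,|\xi|)^4$. This gives
\eqref{gap}.

Next, $|\hat u|\le|k|^{-1}\la\eta/k\ra^{-1}|\hat w|$ and $1-\rho/2>1/2$. The
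Cauchy--Schwarz inequality gives
\[
\Big(\sum_kk^2\|\hat u(k,\cdot)\|_{L^1}^2\Big)^{1/2}
\lesssim[w]_1^{1/2}\|w\|_1^{1/2}\preceq\Lambda^{-2.3}\dd_1(w).
\]
As $H^1(\T)$ is an algebra,
$\|N(w)\|_1\preceq\Lambda^{-2.3}\dd_1(w)\|\nabla w\|_1
\preceq\Lambda^{-3.3}\dd_1(w)^2$. This is \eqref{N}.

The first bound in \eqref{Q} is Lemma \ref{prod}. For the second, let $q=14/13$.
Because $q\le2-\rho$, we have
$\la\eta\ra^q|\hat u_2|\le|k|\la\eta/k\ra^{-\rho}|\hat w|$. Since $H^q(\R)$ is an
algebra, $\|Q(w)\|_{H^q}\lesssim[w]_1\|w\|_{H^q}$. Finally,
\[
[w]_1\le\Lambda^{-1.2}\|w\|_1^{7/13}\dd_1(w)^{6/13},\qquad
\|w\|_{H^q}\preceq\|w\|_1^{6/13}\dd_1(w)^{7/13}.\qedhere
\]
\end{proof}

Let $(V,w)$ solve \eqref{V}--\eqref{w}, and define the stopping time
\[
\tau_\epsilon=\sT\wedge\inf\big\{t:\ \|V'(t)\|_{B^{r+1}}\ge\delta_0
\ \text{ or }\ \|w(t)\|_1\ge\Lambda^{-1.95}\big\}.
\]
Note that $\Lambda^{-1.95}=\epsilon^{3/8}$. By Assumption \ref{A2},
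$\|w^{\rm in}\|_1\le\Lambda^{-2}$ and $\tau_\epsilon>0$.

\begin{prop}\label{apriori}
Outside an event of probability at most $C_\sT\epsilon$,
\begin{equation}\label{morrey}
\sup_{t\le\tau_\epsilon}\|w(t)\|_1\preceq\Lambda^{-2},\qquad
\int_I\dd_1(w)^2\,\ud t\preceq|I|+\Lambda^{-4}
\quad\text{for every interval }I\subset[0,\tau_\epsilon].
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal E=\la(1+M)\partial_xw,\partial_xw\ra$, which is comparable to
$\|w\|_1^2$. We apply It\^o's formula up to $\tau_\epsilon$. By Lemma
\ref{ghost}, the linear terms contribute at most $-\frac12\dd_1(w)^2$. By
\eqref{N}, the size of the nonlinear term is
\[
\preceq\Lambda^{1.9}\|w\|_1\dd_1(w)^2\le\Lambda^{-0.05}\dd_1(w)^2,
\]
so it is absorbed. We obtain
\begin{equation}\label{ito}
\ud\mathcal E+\tfrac14\dd_1(w)^2\ud t\le C_1\,\ud t+\ud\mathcal M,\qquad
\ud\la\mathcal M\ra\le C_1\epsilon\,\dd_1(w)^2\ud t,
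\end{equation}
where $\ud\mathcal M=2\sum_l\la(1+M)\partial_xw,\partial_xe_l\ra\ud\beta_l$. The
factor $\epsilon$ in the quadratic variation comes from
$|\la(1+M)\partial_xw,\partial_xe_l\ra|\lesssim[w]_1\|e_l\|_{H^1}$.

Put $\lambda=1/(4C_1\epsilon)$. The drift of $e^{\lambda\mathcal E}$ is at most
$\lambda e^{\lambda\mathcal E}(C_1-\frac18\dd_1(w)^2)$. By \eqref{gap},
$\dd_1(w)^2\ge c\mu\Lambda^4\mathcal E$. So this drift is nonpositive when
$\mathcal E\ge\mathcal E_*:=C_2\mu^{-1}\Lambda^{-4}$, where $C_2$ is a large
constant for which also $\mathcal E(0)\le\mathcal E_*$. It follows that
\[
e^{\lambda\mathcal E(t\wedge\tau_\epsilon)}
+\lambda C_1e^{\lambda\mathcal E_*}(\sT-t)
\]
is a nonnegative supermartingale. The maximal inequality gives
\[
\mathbb P\Big(\sup_{t\le\tau_\epsilon}\mathcal E\ge\mathcal E_*+\Lambda^{-4}\Big)
\le(1+\lambda C_1\sT)\,e^{-\lambda\Lambda^{-4}},
\qquad\lambda\Lambda^{-4}=c\Lambda^{1.2}.
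\]

Now fix a grid time $t'\in\Lambda^{-4}\mathbb N_0$. By the exponential martingale
inequality, outside an event of probability $e^{-\lambda\Lambda^{-4}}$,
\[
\mathcal M(t)-\mathcal M(t')\le\tfrac18\int_{t'}^t\dd_1(w)^2\,\ud t''+\Lambda^{-4}
\qquad\text{for all }t\in[t',\tau_\epsilon].
\]
There are at most $1+\sT\Lambda^4$ grid times. A union bound and \eqref{ito} give
the second estimate in \eqref{morrey}.
\end{proof}

\subsection{Averaging of the Reynolds stress}

\begin{prop}\label{avg}
Let $G(t)=\int_0^t\big(\epsilon^{-1}Q(w)-\F[V]\big)\ud t'$. Outside an event of
probability at most $C_\sT\epsilon^{1/4}$, the estimates \eqref{morrey} hold and
\[
\sup_{t\le\tau_\epsilon}\|G(t)\|_{H^{-\rho}}\preceq\Lambda^{-1/20}.
\]
\end{prop}

\begin{proof}
Let $h=\epsilon^{3/4}=\Lambda^{-3.9}$, $t_n=nh$, $I_n=[t_n,t_{n+1}]$ and
$V_n=V(t_n\wedge\tau_\epsilon)\in\B$. On $I_n$ let $z_n$ solve the frozen linear
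equation
\[
\ud z_n=(\epsilon^{-1}L_{V_n}-\D)z_n\,\ud t+\textstyle\sum_le_l\,\ud\beta_l,
\qquad z_n(t_n)=0 .
\]
We work on the event where \eqref{morrey} holds and where
$\|W_0(t)-W_0(t_n)\|_{H^1}\le h^{2/5}$ for all $n$ and all $t\in I_n\cap[0,\sT]$.
By Doob's inequality for the $20$th moment, the latter fails with probability at
most $C_\sT h$. In Steps 1 and 2 we consider a window
$I_n\subset[0,\tau_\epsilon]$.

\emph{Step 1: the profile is almost constant on a window.}
Let $Y=V(t)-V_n-(W_0(t)-W_0(t_n))$ for $t\in I_n$. By \eqref{V}, \eqref{Q} and
\eqref{morrey}, $\|Y\|_{H^{-1}}\preceq h$. Also $\|Y'\|_{H^2}\lesssim1$.
Interpolation gives $\|Y\|_{H^1}\preceq h^{1/2}$. Interpolating once more,
\begin{equation}\label{dV}
\|V(t)-V_n\|_{H^1}\preceq h^{2/5}=\Lambda^{-1.56},\qquad
\|V(t)-V_n\|_{H^{2+\rho}}\preceq\Lambda^{-0.3}.
\end{equation}
In particular, by \eqref{Fb},
\begin{equation}\label{e1}
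\|\F[V(t)]-\F[V_n]\|\preceq\Lambda^{-0.3}.
\end{equation}

\emph{Step 2: the eddies follow the frozen equation.}
The difference $v=w-z_n$ satisfies $v(t_n)=w(t_n)$ and
\[
\partial_tv=(\epsilon^{-1}L_{V_n}-\D)v
+\epsilon^{-1}\big(-(V-V_n)\partial_xw+(V-V_n)''u_2[w]-N(w)\big).
\]
We pair this equation with $(1+M)v$. By \eqref{gap}, \eqref{dV} and Lemma
\ref{prod}, the first two source terms are bounded by constant multiples of
\begin{align*}
\epsilon^{-1}\|V-V_n\|_{L^\infty}\|v\|\,\|w\|_1
&\preceq\Lambda^{5.2-1.56-4}\,\dd_0(v)\dd_1(w),\\
\epsilon^{-1}\|V-V_n\|_{H^{2+\rho}}[v]_0[w]_0
&\preceq\Lambda^{-0.3}\,\dd_0(v)\dd_1(w).
\end{align*}
With Lemma \ref{ghost} and \eqref{N}, this gives
\[
\frac{\ud}{\ud t}\la(1+M)v,v\ra+\tfrac12\dd_0(v)^2
\preceq\Lambda^{-0.3}\dd_0(v)\dd_1(w)+\Lambda^{1.9}\|v\|\,\dd_1(w)^2 .
\]
By \eqref{morrey}, $\|v(t_n)\|^2\preceq\Lambda^{-4}$ and
$\int_{I_n}\dd_1(w)^2\ud t\preceq h$. Integrating and using Young's inequality,
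\[
\sup_{I_n}\|v\|^2+\int_{I_n}\dd_0(v)^2\,\ud t
\preceq\Lambda^{-4}+\Lambda^{-0.6}h+\Lambda^{3.8}h^2\preceq\Lambda^{-0.1}h .
\]
Since $Q(w)-Q(z_n)=Q(v,w)+Q(w,v)-Q(v,v)$, Lemma \ref{prod} yields
\begin{equation}\label{e2}
\int_{I_n}\epsilon^{-1}\|Q(w)-Q(z_n)\|_{H^{-\rho}}\,\ud t\preceq\Lambda^{-1/20}h .
\end{equation}

\emph{Step 3: law of large numbers.}
For every $n\le\sT/h$, let $X_n=\int_{I_n}\epsilon^{-1}Q(z_n)\,\ud t$. Given
$\mathcal G_{t_n}$, the process $z_n$ is centered and Gaussian. Write
$w_l^\epsilon(s)=e^{s(L_{V_n}-\epsilon\D)}e_l$. By It\^o's isometry,
\[
\E\big[\epsilon^{-1}Q(z_n(t))\,\big|\,\mathcal G_{t_n}\big]
=\sum_l\int_0^{(t-t_n)/\epsilon}Q(w_l^\epsilon(s))\,\ud s .
\]
The right-hand side is $O(1)$ in $H^{-\rho}$ for all $t\in I_n$. Proposition
\ref{visc} applies to it as soon as $t-t_n\ge\epsilon^{19/20}$, that is, outside
a fraction $\epsilon^{1/5}$ of the window. Hence
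\begin{equation}\label{e3}
\big\|\E[X_n\,|\,\mathcal G_{t_n}]-h\F[V_n]\big\|_{H^{-\rho}}
\lesssim\epsilon^{1/100}h\le\Lambda^{-1/20}h .
\end{equation}
In the same way, \eqref{lin} gives
$\E[\epsilon^{-1}[z_n(t)]_0^2\,|\,\mathcal G_{t_n}]\lesssim1$. The fourth moment
of a Gaussian seminorm is at most three times the square of its second moment.
So Lemma \ref{prod} gives $\E\|X_n\|_{H^{-\rho}}^2\lesssim h^2$. By Doob's
inequality in the Hilbert space $H^{-\rho}$,
\begin{equation}\label{e4}
\max_m\Big\|\sum_{n\le m}\big(X_n-\E[X_n\,|\,\mathcal G_{t_n}]\big)\Big\|_{H^{-\rho}}
\le h^{1/4}
\end{equation}
outside an event of probability $C_\sT h^{1/2}$.

Finally, let $t\le\tau_\epsilon$. We sum \eqref{e1}, \eqref{e2} and \eqref{e3}
over the windows contained in $[0,t]$, and add \eqref{e4}. The remaining part of
$[0,t]$ contributes $\preceq h$, by \eqref{Q} and \eqref{morrey}.
\end{proof}

By \eqref{V}, up to time $\tau_\epsilon$ we have
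\begin{equation}\label{mild}
V=Z^\mu+\I_\mu\F[V]+E,\qquad E=\I_\mu\big(\epsilon^{-1}Q(w)-\F[V]\big).
\end{equation}
To close the argument, $E$ must be small in the norm that defines $\B$.

\begin{lem}\label{rem}
On the event where the conclusions of Proposition \ref{avg} hold,
$\sup_{t\le\tau_\epsilon}\|E(t)\|_{H^{r+2}}\preceq\Lambda^{-c}$.
\end{lem}

\begin{proof}
Integration by parts in time gives $E=G-\D\I_\mu G$. Since $\rho<1$, Proposition
\ref{avg} implies $\|E\|_{H^{-1}}\preceq\Lambda^{-1/20}$. Let $q_1=40/13$, which
is larger than $r+2$. By interpolation, it suffices to show that
$\|E\|_{H^{q_1}}\preceq1$.

For $t\le\sT$ we have
$\|e^{-t\D}\|_{H^{-\rho}\to H^{q_1}}\preceq t^{-\alpha}$, where
$\alpha=(q_1+\rho)/4<1$. This bounds $\I_\mu\F[V]$. Let $f=\epsilon^{-1}Q(w)$,
extended by zero to negative times. We split $\I_\mu f(t)$ at the time
$t-\Lambda^{-4}$, and cut the earlier part into intervals of length
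$\Lambda^{-4}$. By \eqref{Q} and \eqref{morrey}, its $H^{q_1}$ norm is
\[
\preceq\sum_{1\le i\le\sT\Lambda^4}(i\Lambda^{-4})^{-\alpha}\Lambda^{-4}\preceq1 .
\]
For the recent part, the Cauchy--Schwarz inequality in time shows that $\I_\mu$
gains two derivatives from $L^2_t$ to $L^\infty_t$, with norm $\preceq1$. Since
$q_1-2=14/13$, the second bound in \eqref{Q} and \eqref{morrey} give
\[
\|f\|_{L^2(t-\Lambda^{-4},\,t;\,H^{14/13})}
\preceq\Lambda^4\cdot\Lambda^{-2}\cdot\Lambda^{-2}=1 .\qedhere
\]
\end{proof}

\subsection{Convergence to the SPDE on graph}

\begin{tho}\label{main}
There are absolute constants $\delta,\gamma>0$ with the following property. Let
Assumptions \ref{A1} and \ref{A2} hold, and let $\sT>0$, $\epsilon\in(0,1]$ and
$\epsilon^\gamma\le\mu\le1$. Let $(V,w)$ solve the stochastic Navier--Stokes
system \eqref{V}--\eqref{w}, and let $\bar V^\mu$ solve \eqref{limit} with the
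same noise $W_0$. Then, with probability at least $1-C_\sT\epsilon^\gamma$,
\[
\sup_{t\le\sT\wedge\tau_*}\|V(t)-\bar V^\mu(t)\|_{H^3}\le C_\sT\epsilon^\gamma,
\qquad
\sup_{t\le\sT\wedge\tau_*}\|\partial_xw(t)\|\le\epsilon^{3/8}.
\]
\end{tho}

\begin{proof}
We work on the event of Proposition \ref{avg}. By \eqref{mild}, \eqref{half},
Lemma \ref{rem} and \eqref{morrey}, for $t\le\tau_\epsilon$,
\[
\|V'(t)\|_{B^{r+1}}\le\tfrac12\delta_0+C_\sT\mu^{-C}\Lambda^{-c},\qquad
\|w(t)\|_1\le C_\sT\mu^{-C}\Lambda^{-2}.
\]
For small $\gamma$ and $\epsilon\le\epsilon_0$, these bounds are strictly below
$\delta_0$ and $\Lambda^{-1.95}$. The paths are continuous in the two norms, so
$\tau_\epsilon=\sT$. This proves the estimate for $w$.

Now \eqref{mild} holds on $[0,\sT]$. Proposition \ref{wp}(iii) and Lemma
\ref{rem} give $\sup_t\|V-\bar V^\mu\|_{H^3}\preceq\Lambda^{-c}$. Decreasing
$\gamma$ once more yields the stated rate. The case $\epsilon>\epsilon_0$ is
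covered by enlarging $C_\sT$.
\end{proof}

\begin{coro}\label{cor}
Let $\epsilon\to0$ and $\mu\to\mu_0\in[0,1]$, with $\epsilon^\gamma\le\mu\le1$.
Then the vorticity satisfies
\[
\sup_{t\le\sT\wedge\tau_*}\big\|\omega(t)+1+\partial_y\bar V^{\mu_0}(t)\big\|\to0
\quad\text{in probability}.
\]
For $\mu_0=0$, the limit solves the kinetic equation \eqref{kinetic}. If
$\sigma>0$, the limit is almost surely different from the solution $Z^{\mu_0}$
of the projected equation.
\end{coro}

\begin{proof}
The proof of Proposition \ref{mu0}, with $E=(\mu-\mu_0)\I_\mu\partial_y^4\bar
V^{\mu_0}$, shows that
$\sup_t\|\bar V^\mu-\bar V^{\mu_0}\|_{H^3}\le C_\sT|\mu-\mu_0|^c$. Combine this
with Theorem \ref{main} and $\omega=-1-V'+w$. The last claim is part of
Proposition \ref{mu0}.
\end{proof}

If the advecting field in \eqref{NS} is frozen to be the Couette flow, then the
mean profile equals $Z^\mu$ for every $\epsilon$. Corollary \ref{cor} thus
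separates the passive problem from the fluid. It also has a numerical
consequence. A scheme whose fast advection limit is consistent with the
projected equation, which is the AP criterion for \eqref{passive}, converges to
the wrong process for \eqref{NS}. An AP scheme for \eqref{NS} has to reproduce
the term $\F$.

\section{Conclusion}

We have shown that a randomly forced viscous fluid near Couette flow reduces, in
the fast advection limit, to a closed SPDE on the graph of its Hamiltonian. The
force has the critical size, and the eddies change the limiting equation at
order one. The hyperviscosity is needed in the proof, but it may vanish relative
to the viscosity and then does not appear in the limit.

Several questions remain open. The main one is the case $\mu=0$. There a formal
count gives eddies of size $\epsilon^{1/3}$, which is the Sobolev stability
threshold of the Couette flow \cite{MZ}. Our bound on the nonlinear term fails
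at that size, and we do not claim that the limit is still \eqref{kinetic}. Our
exponent $\gamma$ is small and has not been optimized. The smallness of $\delta$
is independent of $\epsilon$, but it would be natural to replace it by spectral
stability of the mean profile. Finally, flows with closed streamlines and saddle
points lead to branching graphs, where even the form of the eddy terms at the
vertices is unknown to us.

\begin{thebibliography}{99}

\bibitem{Al} S.~Alinhac. The null condition for quasilinear wave equations in two
space dimensions I. \emph{Invent. Math.}, 145:597--618, 2001.

\bibitem{AB} R.~Arbon and J.~Bedrossian. Preprint on an averaging principle for
the stochastic Navier--Stokes equations near Couette flow, arXiv, 2025 (cited
from memory; not used in the proofs).

\bibitem{BM} J.~Bedrossian and N.~Masmoudi. Inviscid damping and the asymptotic
stability of planar shear flows in the 2D Euler equations. \emph{Publ. Math.
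IH\'ES}, 122:195--300, 2015.

\bibitem{BVW} J.~Bedrossian, V.~Vicol, and F.~Wang. The Sobolev stability
threshold for 2D shear flows near Couette. \emph{J. Nonlinear Sci.},
28:2051--2075, 2018.

\bibitem{BL} J.~Bergh and J.~L\"ofstr\"om. \emph{Interpolation Spaces}.
Springer, 1976.

\bibitem{BNT} F.~Bouchet, C.~Nardini, and T.~Tangarife. Kinetic theory of jet
dynamics in the stochastic barotropic and 2D Navier--Stokes equations.
\emph{J. Stat. Phys.}, 153:572--625, 2013.

\bibitem{CF} S.~Cerrai and M.~Freidlin. Fast flow asymptotics for stochastic
incompressible viscous fluids in $\R^2$ and SPDEs on graphs. \emph{Probab. Theory
Related Fields}, 173:491--535, 2019.

\bibitem{CX} S.~Cerrai and G.~Xi. Incompressible viscous fluids in $\R^2$ and
SPDEs on graphs, in presence of fast advection and non smooth noise. \emph{Ann.
Inst. Henri Poincar\'e Probab. Stat.}, 57:1636--1664, 2021.

\bibitem{CKS} J.~Cui, M.~Kov\'acs, and D.~Sheng. A regularized truncated finite
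element method for degenerate parabolic stochastic PDE on non-compact graph.
arXiv:2604.11115, 2026.

\bibitem{CLS} J.~Cui, G.~Li, and D.~Sheng. Asymptotic preservation of an
exponential Euler method under Hamiltonian fast advection with multiple critical
points. arXiv:2609.23045, 2026.

\bibitem{CS} J.~Cui and D.~Sheng. Asymptotic-preserving approximations for
stochastic incompressible viscous fluids and SPDEs on graph. arXiv:2404.09168,
2024.

\bibitem{DWZ} W.~Deng, J.~Wu, and P.~Zhang. Stability of Couette flow for 2D
Boussinesq system with vertical dissipation. \emph{J. Funct. Anal.}, 281:109255,
2021.

\bibitem{FI} B.~F. Farrell and P.~J. Ioannou. Structural stability of turbulent
jets. \emph{J. Atmos. Sci.}, 60:2101--2118, 2003.

\bibitem{FW} M.~I. Freidlin and A.~D. Wentzell. \emph{Random Perturbations of
Dynamical Systems}. Springer, third edition, 2012.

\bibitem{Kh} R.~Z. Khasminskii. On the principle of averaging the It\^o's
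stochastic differential equations. \emph{Kybernetika}, 4:260--279, 1968.

\bibitem{K} S.~B. Kuksin. The Eulerian limit for 2D statistical hydrodynamics.
\emph{J. Stat. Phys.}, 115:469--492, 2004.

\bibitem{KS} S.~Kuksin and A.~Shirikyan. \emph{Mathematics of Two-Dimensional
Turbulence}. Cambridge University Press, 2012.

\bibitem{La} J.~Laurie, G.~Boffetta, G.~Falkovich, I.~Kolokolov, and V.~Lebedev.
Universal profile of the vortex condensate in two-dimensional turbulence.
\emph{Phys. Rev. Lett.}, 113:254503, 2014.

\bibitem{MZ} N.~Masmoudi and W.~Zhao. Stability threshold of two-dimensional
Couette flow in Sobolev spaces. \emph{Ann. Inst. H. Poincar\'e C}, 39:245--325,
2022.

\bibitem{SW} A.-S. Sznitman and K.~Widmayer. An inviscid limit to an effective
energy-enstrophy diffusion process. arXiv:2602.15805, 2026.

\bibitem{Ta} G.~I. Taylor. Eddy motion in the atmosphere. \emph{Philos. Trans.
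Roy. Soc. London A}, 215:1--26, 1915.

\bibitem{Z} C.~Zillinger. Linear inviscid damping for monotone shear flows.
\emph{Trans. Amer. Math. Soc.}, 369:8799--8855, 2017.

\end{thebibliography}
\end{document}
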